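\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathscr D}
\newcommand{\D}{\mathrm D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\nab}{\mathring\nabla}
\newcommand{\scrim}{\mathscr I^-}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{Vacuum space-times with slowly decaying data\\ on past null infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
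\maketitle

\begin{abstract}
In every dimension $n+1\ge4$ we construct vacuum space-times with a freely
prescribed radiation field on past null infinity, of any size, and of any order
at past timelike infinity below the scale-invariant one. In four dimensions the
news may decay like an arbitrarily small inverse power of advanced time. The
solutions are classified by their radiation field and a supertranslation.
\end{abstract}

\noindent\hspace{2.1em} PACS: 04.20.Ex, 04.20.Ha

\tableofcontents

\section{Introduction}

A vacuum gravitational field which disperses in the remote past should be
determined by the radiation entering through past null infinity $\scrim$.
Friedrich~\cite{F86} formulated this as a characteristic problem on the
light-cone of past timelike infinity $i^-$. Building on~\cite{F13}, Chru\'sciel
and Paetz~\cite{CP} solved that problem near $i^-$, in four dimensions, for data
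induced on the cone by a smooth space-time tensor. Such cone-smooth data are very
special. Their Bondi news decays like the fourth inverse power of advanced time,
and has a full expansion in integer powers with finitely many spherical harmonics
in each coefficient. We show here that no expansion is needed, that any positive
power of decay suffices, and that there is a corresponding theorem in every
dimension.

The statements require some notation. Let $n\ge3$ and $p=(n-1)/2$. Let
$y^\mu=(t,\vec y)$ be Cartesian coordinates for the Minkowski metric $\eta$ on
$\mathbb R^{1+n}$, and put $r=|\vec y|$, $u=t-r$. \emph{We orient time so that
$\partial_t$ points to the past.} Thus $u$ is minus the advanced time, $\scrim$
is approached as $r\to\infty$ at fixed $u$, and $i^-$ as $u\to\infty$. In the
coordinates $(u,r,x^A)$, to which $\partial_u$ and $\partial_r$ always refer,
\[
 \eta=-du^2-2\,du\,dr+r^2s_{AB}\,dx^Adx^B ,
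\]
where $s$ is the unit round metric on $S^{n-1}$, with covariant derivative $\D$.

On a set $\{u\ge a,\ t\ge T\}$ with $a>0$, let $\F^{m,b}$ be the space of smooth
functions such that, for all $k$ and $\alpha$,
\begin{equation}\label{defF}
 |Z^k\partial^\alpha\phi|\lesssim w_{m,b+|\alpha|},
 \qquad w_{m,b}:=t^{-b}+t^{-m}u^{m-b}.
\end{equation}
Here $\partial^\alpha$ is a Cartesian derivative, and $Z^k$ is any product of $k$
of the fields $y^\mu\partial_\mu$ and $y^i\partial_j-y^j\partial_i$. The index
$b$ measures decay at $i^-$, and $m$ the decay at $\scrim$ of the radiating part
of $\phi$. We write $\F^\infty$ for the functions whose derivatives of all orders
$\ge0$ decay faster than any power of $t$. These definitions apply to the
Cartesian components of space-time tensors, and to the $s$-orthonormal components
of tensors on the spheres.

Let $\delta>0$. We call a metric \emph{$\delta$-admissible} if it differs by an
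element of $\F^\infty$ from a metric $g$ with $g-\eta\in\F^{p,\delta}$ which is
in Bondi gauge for $r\ge t/2$:
\begin{equation}\label{bondi}
 g_{rr}=g_{rA}=0,\qquad \det g_{AB}=\det(r^2s_{AB}).
\end{equation}
It has \emph{radiation field} $C_{AB}(u,x^C)$ if
\begin{equation}\label{rad}
 \lim_{r\to\infty}r^{p}\,\partial_u^j\big(r^{-2}g_{AB}-s_{AB}\big)
 =\partial_u^jC_{AB}\qquad\text{for all integers $j\ge0$ with $j>p-\delta$.}
\end{equation}
For $n=3$ this includes $j=1$, so that the news $\partial_uC$ is attained for
every $\delta>0$. Our main result is:

\begin{theorem}\label{T1}
Let $n\ge3$, $u_0>0$ and $\delta>0$, with $2\delta\notin\Z$. Let $C_{AB}$ be any
smooth, symmetric, $s$-trace-free tensor on $[u_0,\infty)\times S^{n-1}$ with
\begin{equation}\label{data}
 |\partial_u^j\D^kC|\lesssim u^{p-\delta-j}\qquad\text{for all $j,k\ge0$.}
\end{equation}
There exists a smooth, globally hyperbolic, past causally geodesically complete
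vacuum space-time, containing a coordinate region $\{u\ge u_0,\ t\ge T\}$ on
which its metric $g$ is $\delta$-admissible and has radiation field $C$. More
precisely, for some $\epsilon>0$,
\begin{equation}\label{expansion}
 r^{-2}g_{AB}-s_{AB}-r^{-p}C_{AB}\in\F^{p+\epsilon,\delta}
 \qquad\text{for $r\ge t/2$.}
\end{equation}
\end{theorem}

No smallness is assumed, and the solution reaches the whole portion of $\scrim$
on which the data are given. The conditions $u_0>0$ and $2\delta\notin\Z$ can be
met by translating $t$ and by slightly decreasing $\delta$. The value $\delta=0$
is the scale-invariant one. For $n=3$ the theorem allows unbounded shear when
$\delta<1$, and infinite incoming energy when $\delta<1/2$.

For fast decay the radiation field determines the solution. For slow decay
exactly one function on the sphere is left free:

\begin{theorem}\label{T2}
Let $n,u_0,\delta$ be as above, let $u_1>u_0$, and let $g,g'$ be
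$\delta$-admissible vacuum metrics on $\{u\ge u_0,\ t\ge T\}$ with the same
radiation field.
\begin{enumerate}
\item The limit
 \[
  \mu_{AB}:=\lim_{t\to\infty}r^{-1}(g'_{AB}-g_{AB})\big|_{r=t/2}
 \]
 exists, and is the trace-free part of $2\D_A\D_Bf$ for some
 $f\in C^\infty(S^{n-1})$. It vanishes if $\delta>1$.
\item If $\mu=0$, then $\Phi^*g'=g$ on a set $\{u\ge u_1,\ t\ge T_1\}$, where
 $\Phi$ is a diffeomorphism onto its image with $\Phi-\mathrm{id}\in\F^\infty$
 for $r\ge t/2$.
\item If $\delta<1$, then for given $g$ every $f\in C^\infty(S^{n-1})$ arises
 from some such $g'$, defined on a set $\{u\ge u_1,\ t\ge T_1\}$.
\end{enumerate}
\end{theorem}

Besides~\cite{CP}, the closest earlier result is that of Wang~\cite{Wang}. It is
global, but requires $n\ge4$ and a small radiation field which decays at timelike
infinity; in our notation $\delta>p$. For $n=3$, Lindblad and Schlue~\cite{LS}
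solve the problem from infinity for semilinear models of the Einstein equations,
and Dafermos, Holzegel and Rodnianski~\cite{DHR} construct black holes from
exponentially decaying data. The theorems of~\cite{Kannar,HVZ,KK} use additional
data on a null hypersurface transverse to $\scrim$, and do not reach $i^-$; those
of Kadar and Kehrberger~\cite{KK} allow slow decay near spatial infinity. Formal
expansions at null infinity in all dimensions are studied in~\cite{MSP}. For the
Cauchy problem with small data, arbitrarily slow decay has been treated by
Shen~\cite{Shen} and by LeFloch and Ma~\cite{LM}, and borderline decay
in~\cite{Shen2}. In those works the radiation is not prescribed.

\subsection{Strategy of the proof}

When $\delta$ is small the metric approaches $\eta$ only like $r^{-\delta}$. The
conformal field equations are then of no use, the light-cones drift by
$r^{1-\delta}$ in harmonic coordinates, and there is no finite energy to start
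from.

As in~\cite{CP}, we first solve the equations up to errors of infinite order, and
then remove the errors. The unknown is the densitized inverse metric, in terms of
which the Bondi conditions are linear. The approximate solution is built by
repeatedly inverting the Einstein operator linearized at $\eta$, and returning to
the Bondi gauge after each step. This device comes from post-Minkowskian
theory~\cite{Blanchet,DB,BCFOS}, where it produces formal series in the
amplitude. We show that each step gains a fixed power of $t$, whatever the
amplitude. The spaces $\F^{m,b}$ are chosen for this purpose: they separate the
slowly decaying part of the field from its radiating part. The flat wave equation
can be solved in them for every $b>0$, since enough time derivatives restore
finite energy. A single quadratic term, responsible for the Bondi mass loss,
decays too slowly, and is absorbed by a Kerr--Schild correction.

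The use of the Bianchi identity to continue the iteration, and the final
correction in a wave-map gauge, follow the pattern of Hintz's construction of
asymptotically de Sitter metrics~\cite{Hintz}. Successive linear corrections are
also used in~\cite{LM}. The final correction is made in Section~\ref{s2}, and the
iteration in Section~\ref{s3}. In Section~\ref{s4} the same iteration is applied
to the difference of two solutions. The linear lemmas are proved in the
appendices.

\section{From approximate metrics to vacuum metrics}\label{s2}

We work on $\cD_a=\{u\ge a\}$, and start with the elementary properties of
$\F^{m,b}$. These spaces shrink as $m$ or $b$ increases, and
\[
 t^{-c}\F^{m,b}=\F^{m+c,b+c},\qquad \partial\F^{m,b}\subset\F^{m,b+1}.
\]
On $\{r\le3t/4\}$ we have $u\simeq t$. There $m$ plays no role, and \eqref{defF}
says that $\phi$ is a \emph{symbol of order $-b$}, that is,
$|\partial^\alpha\phi|\lesssim t^{-b-|\alpha|}$. Multiplying out the weights
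gives
\begin{equation}\label{product}
 \F^{m,b}\cdot\F^{m',b'}\subset\F^{M,b+b'},\qquad M=\min(m+b',\,m'+b,\,m+m').
\end{equation}
By the chain rule, $A(\phi)-A(0)\in\F^{m,b}$ if $A$ is smooth,
$\phi\in\F^{m,b}$ and $m,b>0$.

On $\{r\ge t/4\}$ we have $r\partial_r=y^\mu\partial_\mu-u\partial_t$ and
$\partial_u=\partial_t$. Since $u\,w_{m,b+1}\le w_{m,b}$ and
$t^{-1}w_{m,b}\le w_{m,b+1}$, condition \eqref{defF} is there equivalent to
\begin{equation}\label{defF2}
 |\partial_u^j(r\partial_r)^i\D^k\phi|\lesssim w_{m,b+j}
 \qquad\text{for all $i,j,k$.}
\end{equation}
Put $L=\partial_r$. Its Cartesian components depend only on the angles, and
$L_\mu:=\eta_{\mu\nu}L^\nu=-\partial_\mu u$. We can write
$\partial_\mu=-L_\mu\partial_t+\bar\partial_\mu$, where $\bar\partial_\mu$ is a
combination of $\partial_r$ and $r^{-1}\D$. Thus, on $\{r\ge t/4\}$,
\begin{equation}\label{good}
 \bar\partial_\mu:\F^{m,b}\to\F^{m+1,b+1},\qquad
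 \partial_\mu\partial_\nu-L_\mu L_\nu\partial_t^2:\F^{m,b}\to\F^{m+1,b+2}.
\end{equation}
We fix a smooth cut-off $\chi=\chi(r/t)$, equal to $1$ for $r\ge t/2$ and to $0$
for $r\le t/3$.

From now on $\delta$ is as in Theorem~\ref{T1}, and $\epsilon$ is chosen so that
\begin{equation}\label{eps}
 0<2\epsilon\le\min(\delta,1),\qquad
 \delta+j\epsilon\notin\tfrac12\Z\quad\text{for all $j\in\Z$.}
\end{equation}
The second condition excludes only countably many values. It guarantees the
hypotheses $m-b\notin\Z$ and $b\ne1$ of the appendices in all our applications.

We describe a metric $g$ by the symmetric tensor $H$ defined by
\[
 \fg^{\mu\nu}:=\sqrt{|\det g|}\,g^{\mu\nu}=\eta^{\mu\nu}+H^{\mu\nu},
 \qquad g^{\mu\nu}=|\det\fg|^{-1/(n-1)}\fg^{\mu\nu}.
\]
Call a symmetric tensor $H$ \emph{tangential} if $H^{\mu\nu}L_\nu=0$ for
$r\ge t/2$. In the coordinates $(u,r,x^A)$ this says that $g^{uu}=g^{uA}=0$ and
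$\sqrt{|\det g|}\,g^{ur}=-r^{n-1}\sqrt{\det s}$, which is \eqref{bondi}. Let
$\X_0$ be the space of tangential tensors in $\F^{p,\delta}$. Then $g$ is
$\delta$-admissible if and only if $H\in\X_0+\F^\infty$.

Elements of $\X_0$ are $O(t^{-2\epsilon})$. Cutting them off on the compact set
$\cD_a\cap\{t\le T\}$ affects none of the memberships asserted below. We do this
tacitly whenever $H$ has to be small enough to define a Lorentzian metric.

Let $\hat H_{AB}$ be the $s$-trace-free part of $r^{-2}H_{AB}$, indices being
lowered with $\eta$. We have $g=\eta-H+(n-1)^{-1}(\tr_\eta H)\,\eta+O(H^2)$, and
for tangential $H$ only the angular components contribute to the trace. Hence, by
\eqref{product},
\begin{equation}\label{gAB}
 r^{-2}g_{AB}-s_{AB}+\hat H_{AB}\in\F^{p+\epsilon,\delta}
 \qquad\text{for $H\in\X_0$, $r\ge t/2$.}
\end{equation}

Errors in $\F^\infty$ are most easily removed in hyperbolic coordinates. Put
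$\tau^2=(t-a)^2-r^2$ and $\rho=\log\tau$. On $\cD_a\cap\{\tau\ge1\}$,
\[
 \eta=\tau^2\gamma,\qquad \gamma=-d\rho^2+h,
\]
where $h$ is the metric of hyperbolic space $\Hn$. Let $\nab$ be the connection
of $\gamma$. In the rest of this section norms are taken with respect to
$d\rho^2+h$. A tensor $\psi$ is \emph{rapidly decreasing} if the $L^2(\Hn)$ norms
of all $\nab^k\psi$ are $O(e^{-N\rho})$ for every $N$.

\begin{lemma}\label{Lmilne}
If $H\in\X_0$, then $|\nab^k(\tau^{-2}g-\gamma)|\lesssim t^{-2\epsilon}$ for all
$k$. Tensors in $\F^\infty$ are rapidly decreasing. Rapidly decreasing tensors
are in $\F^\infty$ on $\{u\ge a'\}$ for every $a'>a$.
\end{lemma}

\begin{proof}
For $r\le3t/4$ and large $t$ we have $\tau\simeq t$, and the first claim is the
symbol estimate. For $r\ge t/2$ write $t-a=\tau\cosh\theta$, $r=\tau\sinh\theta$,
and let $\mathring e_A$ be a local orthonormal frame of $s$. Consider the
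following null frame of $\gamma$, a version of the edge-b frame of~\cite{HV}:
\[
 e_+=\partial_\rho+\partial_\theta=\tau e^\theta L,\qquad
 e_-=\partial_\rho-\partial_\theta=(u-a)(2\partial_u-\partial_r),\qquad
 e_A=\frac{\mathring e_A}{\sinh\theta}.
\]
Its connection coefficients are bounded together with all their frame
derivatives. Its members are combinations of $u\partial_u$, $r\partial_r$ and
$\mathring e_A$, with coefficients having the same property. Since $H$ is
tangential, the contravariant tensor $\tau^2H$ is a combination of tensor
products of $\tau L=e^{-\theta}e_+$ and $\tau r^{-1}\mathring e_A=e_A$, with
coefficients in $\F^{p,\delta}$. By \eqref{defF2} all frame derivatives of these
coefficients are $O(t^{-2\epsilon})$. The first claim follows, because
$\tau^2g^{-1}$ is algebraically determined by $\gamma$ and $\tau^2H$.

The transition matrices between this frame and the Cartesian one, and their
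derivatives, are bounded by powers of $t$. Moreover $t\ge\tau\cosh\theta$, while
$\tau^2\ge(a'-a)(t-a)$ on $\{u\ge a'\}$. With the Sobolev embedding on $\Hn$ this
gives the other claims.
\end{proof}

\begin{lemma}\label{Lenergy}
Consider, for large $\rho$, a system for a tensor field $\psi$ of the form
\begin{equation}\label{system}
 A^{\mu\nu}(y,\psi)\nab_\mu\nab_\nu\psi=B(y,\psi,\nab\psi)+F .
\end{equation}
Suppose that, for small $(\psi,\nab\psi)$, the functions $A$ and $B$ are bounded
with all derivatives and $A$ is uniformly close to $\gamma^{-1}$. Suppose that
$B(y,0,0)=0$ and that $F$ is rapidly decreasing. Then there is a rapidly
decreasing solution on some set $\{\rho\ge\rho_0\}$. If $F=0$, every rapidly
decreasing solution vanishes for large $\rho$.
\end{lemma}

\begin{proof}
Let $\cE_k(\rho)=\|\psi\|_{H^{k+1}}+\|\partial_\rho\psi\|_{H^k}$ and fix an
integer $k_0>n/2+2$. As $\Hn$ has bounded geometry, the Sobolev and Moser
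inequalities and the local theory of quasilinear wave
equations~\cite[Chapter~16]{Taylor} apply uniformly. They give $c>0$ and
constants $c_k$, $k\ge k_0$, such that
\begin{equation}\label{gronwall}
 \cE_k(\rho)\le c_k e^{c_k(\rho_1-\rho)}\cE_k(\rho_1)
 +c_k\int_\rho^{\rho_1}e^{c_k(\rho'-\rho)}\|F(\rho')\|_{H^k}\,d\rho'
\end{equation}
whenever $\cE_{k_0}\le c$ on $[\rho,\rho_1]$. The solution can be continued as
long as this bound persists.

Solve towards decreasing $\rho$, with zero data at $\rho_1$. The integral in
\eqref{gronwall} is $O(e^{-N\rho})$ for every $N$, uniformly in $\rho_1$. Taking
$k=k_0$, a continuity argument shows that the solution exists, with
$\cE_{k_0}\le c/2$, down to a value $\rho_0$ independent of $\rho_1$. Then
\eqref{gronwall} bounds all $\cE_k$, and the equation bounds the higher
$\rho$-derivatives. A subsequence converges as $\rho_1\to\infty$ to the required
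solution. For the last claim let $\rho_1\to\infty$ in \eqref{gronwall}.
\end{proof}

\begin{proposition}\label{Pexact}
Let $\tilde g$ be the metric of some $H\in\X_0$ on $\cD_a$, and suppose that
$\Ric(\tilde g)\in\F^\infty$. Let $a'>a$.
\begin{enumerate}
\item For large $\tau_0$ there is a globally hyperbolic, past causally
 geodesically complete vacuum metric $g$ on $\{\tau>\tau_0\}$, with
 $g-\tilde g\in\F^\infty$ on a set $\{u\ge a',\ t\ge T\}$.
\item Two vacuum metrics on $\cD_a\cap\{t\ge T\}$ which differ from $\tilde g$ by
 elements of $\F^\infty$ are isometric for large $\tau$. The isometry differs
 from the identity by an element of $\F^\infty$ on a set
 $\{u\ge a',\ t\ge T'\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Put $g=\tilde g+\tau^2\psi$ and consider the reduced equation
\begin{equation}\label{reduced}
 R_{\mu\nu}[g]-\nabla_{(\mu}W_{\nu)}=0,\qquad
 W_\nu:=g_{\nu\sigma}g^{\alpha\beta}
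 (\Gamma^\sigma_{\alpha\beta}-\tilde\Gamma^\sigma_{\alpha\beta}).
\end{equation}
The factor $\tau^2=e^{2\rho}$ enters the Christoffel symbols only through the
parallel form $d\rho$. So, by Lemma~\ref{Lmilne}, equation \eqref{reduced} has
the form \eqref{system} with $F=2\Ric(\tilde g)$. Let $\psi$ be a rapidly
decreasing solution. Then $W$ is rapidly decreasing, and the Bianchi identity
gives $\Box_gW_\nu+R_\nu{}^\mu W_\mu=0$. Multiplied by $\tau^2$, this has the
form \eqref{system} with $F=0$. Hence $W=0$ and $\Ric(g)=0$ for large $\tau$.

Since $\tau^{-2}g$ is uniformly close to $\gamma$ and $\Hn$ is complete, the
level sets of $\tau$ are Cauchy surfaces. Lemma~\ref{Lmilne} gives
$\nabla d\tau=-\tau h+O(\tau^{1-2\epsilon})$. The tangent of a past-directed,
affinely parameterized causal geodesic has norm $O(\dot\tau/\tau)$. Therefore
$\ddot\tau\le c\,\tau^{-1-2\epsilon}\dot\tau^2$, and $\dot\tau$ is bounded. If
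the geodesic is inextendible then $\tau\to\infty$ along it, so it is complete.

2. Call the metrics $g$ and $g'$. We look for a wave map $\Psi$ from $g'$ to $g$
of the form $\Psi(y)=\exp_y\psi(y)$, where $\exp$ is the exponential map of
$d\rho^2+h$. Multiply the wave map equation by $\tau^2$ and by the inverse of the
differential of $\exp_y$ at $\psi$. It then has the form \eqref{system}, and $F$
is rapidly decreasing because $g'-g$ is. A rapidly decreasing solution defines a
diffeomorphism for large $\tau$. The metric $\Psi_*g'$ is vacuum, and has $W=0$
relative to $g$. It thus solves \eqref{reduced} with $g$ in place of $\tilde g$,
in which case $F=0$. As $\Psi_*g'-g$ is rapidly decreasing, it vanishes for large
$\tau$.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{s3}

The Landau--Lifshitz form of the Einstein tensor $G^{\mu\nu}$
(\cite[\S96]{LL}; see~\cite{BDE} for general $n$) is
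\begin{align}
 E^{\mu\nu}(H):=2|\det g|\,G^{\mu\nu}
 ={}&\fg^{\alpha\beta}\partial_\alpha\partial_\beta H^{\mu\nu}
 +\fg^{\mu\nu}\partial_\alpha\partial_\beta H^{\alpha\beta}\nonumber\\
 &-2\fg^{\alpha(\mu}\partial_\alpha\partial_\beta H^{\nu)\beta}
 +\Lambda^{\mu\nu}.\label{LLform}
\end{align}
Here $\Lambda$ is a linear combination, with constant coefficients, of
contractions of $\partial H\otimes\partial H$ with $\fg$ and its inverse. We
shall not need the coefficients. Write $E=\cL+Q$, with linear part
\[
 \cL H^{\mu\nu}=\Box H^{\mu\nu}+\eta^{\mu\nu}\partial_\alpha(\Div H)^\alpha
 -2\partial^{(\mu}(\Div H)^{\nu)},
\]
where $\Box$ is the flat wave operator and
$(\Div H)^\nu=\partial_\mu H^{\mu\nu}$. We have $\Div\cL=0$ and $\cL\cG=0$, where
\[
 (\cG\xi)^{\mu\nu}=\partial^\mu\xi^\nu+\partial^\nu\xi^\mu
 -\eta^{\mu\nu}\partial_\alpha\xi^\alpha .
\]
The Bianchi identity reads
\begin{equation}\label{bianchi}
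 (\Div E)^\nu=\Gamma^\mu_{\mu\lambda}E^{\lambda\nu}
 -\Gamma^\nu_{\mu\lambda}E^{\mu\lambda}.
\end{equation}

Set $m_j=p+j\epsilon$ and $b_j=\delta+j\epsilon$. For $j\ge1$ the corrections and
the errors will lie in the spaces of symmetric tensors
\begin{align*}
 \X_j&=\{K+\chi\phi\,L\otimes L:\ K\in\F^{m_j,b_j}\text{ tangential},\
 \phi\in\F^{m_{j-1},b_j}\},\\
 \Y_j&=\{F+\chi e\,L\otimes L:\ F\in\F^{m_j+1,b_j+2},\
 e\in\F^{m_{j-1}+1,b_j+2}\}.
\end{align*}
Note that $\X_{j+1}\subset\F^{m_j,b_{j+1}}\cap\X_j$ for $j\ge0$, and that
$\hat K\in\F^{m_j,b_j}$ for $K\in\X_j$.

\begin{lemma}\label{Lnonlinear}
If $H\in\X_0$ and $K\in\X_j$, $j\ge0$, then $Q(H+K)-Q(H)\in\Y_{j+1}$.
\end{lemma}

\begin{proof}
On $\{r\le3t/4\}$ it suffices to add the orders of symbols, so we work on
$\{r\ge t/2\}$. Substitute $\partial_\mu=-L_\mu\partial_t+\bar\partial_\mu$ in
\eqref{LLform}. In each term of $Q$ with second derivatives, a derivative index
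is contracted with an index of $H$. Hence the part $L_\alpha L_\beta\partial_t^2$
drops out. Next consider the part of $\Lambda$ in which both derivatives are
replaced by $-L_\alpha\partial_t$. Since $\fg^{\alpha\beta}L_\beta=L^\alpha$, any
contraction of $L$ with $L$ or with $\partial_tH$ vanishes. Only the terms in
which the two factors $L$ carry the free indices survive. Therefore
\begin{equation}\label{structure}
 Q(H)=B_H(\partial_tH,\partial_tH)\,L\otimes L+\sum H\cdot PH
 +\sum A(H,x^A)\cdot\partial H\cdot\bar\partial H .
\end{equation}
Here the $A$'s are smooth, and each $P$ maps $\F^{m,b}$ to $\F^{m+1,b+2}$ by
\eqref{good}. The form $B_H(X,Y)$ is a linear combination of $\tr(XY)$ and
$\tr X\,\tr Y$, with traces taken with respect to $\fg$. In particular
\begin{equation}\label{Bnull}
 B_H(X,L\otimes L)=0\qquad\text{for tangential $X$.}
\end{equation}

Now let $K\in\F^{m,b}$ be tangential, with $b\ge\delta$ and
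$p\le m\le p+b-2\epsilon$. Let $H_1,H_2$ stand for elements of
$\F^{p,2\epsilon}$, such as $H$ and $H+K$. Using $p\ge1\ge2\epsilon$, the rules
\eqref{product} and \eqref{good} give
$PH_1,\ \partial H_1\cdot\partial H_2\in\F^{p+1,2+2\epsilon}$, and then
\begin{gather*}
 H_1\cdot PK,\quad K\cdot PH_1,\quad \partial H_1\cdot\bar\partial K,\quad
 \bar\partial H_1\cdot\partial K,\quad K\cdot\partial H_1\cdot\partial H_2
 \ \in\ \F^{m+1+2\epsilon,\,b+2+2\epsilon},\\
 \partial H_1\cdot\partial K\in\F^{m+1,\,b+2+2\epsilon}.
\end{gather*}
Both spaces are preserved under multiplication by smooth functions of $H$, $K$
and the angles. Taking differences in \eqref{structure} we obtain
\begin{equation}\label{difference}
 Q(H+K)-Q(H)\in\F^{m+1+2\epsilon,\,b+2+2\epsilon}
 +\F^{m+1,\,b+2+2\epsilon}\,L\otimes L .
\end{equation}
The last summand comes only from the terms of $B$ containing $\partial_tK$. By
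\eqref{Bnull} it is absent when $K$ is a multiple of $L\otimes L$.

Finally, write $K\in\X_j$ as $K'+\chi\phi L\otimes L$, with $\phi=0$ if $j=0$.
Apply \eqref{difference} to $K'$ with $(m,b)=(m_j,b_j)$. Then apply it to
$\chi\phi L\otimes L$ with $(m,b)=(m_{j-1},b_j)$, and with $H+K'$ in place of
$H$. Both contributions lie in $\Y_{j+1}$.
\end{proof}

\begin{lemma}\label{Llinear}
If $F\in\Y_j$, $j\ge1$, and $\Div F=0$, then $F=\cL K$ for some $K\in\X_j$.
\end{lemma}

\begin{proof}
We shall use
\begin{equation}\label{box}
 \Box=-2\partial_t\Big(\partial_r+\frac pr\Big)+\partial_r^2
 +\frac{2p}r\partial_r+\frac1{r^2}\D^A\D_A ,
\end{equation}
and $\Div(\phi L\otimes L)=(\partial_r\phi+2p\phi/r)L$. For $\phi\in\F^{m,b}$,
modulo $\F^{m+2,b+2}$, the three terms of $\cL(\chi\phi L\otimes L)$ are
$\chi L\otimes L$ times $-2\partial_t(\partial_r+p/r)\phi$, $0$ and
$2\partial_t(\partial_r+2p/r)\phi$. Hence
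\begin{equation}\label{KS}
 \cL(\chi\phi L\otimes L)-\frac{2p}r\,\chi\,\partial_t\phi\,L\otimes L
 \in\F^{m+2,b+2}.
\end{equation}
Let $e$ be as in the definition of $\Y_j$. By Lemma~\ref{Lint} there is
$\phi\in\F^{m_{j-1},b_j}$ with $2p\,\partial_t\phi=r\chi e$. By \eqref{KS}, the
divergence-free tensor $F_1=F-\cL(\chi\phi L\otimes L)$ lies in
$\F^{m_j+1,b_j+2}$.

As $m_j>p$, Lemma~\ref{Lwave} gives a symmetric $K_1\in\F^{m_j,b_j}$ with
$\Box K_1=F_1$. Its divergence solves the homogeneous wave equation, and vanishes
by the same lemma. Thus $\cL K_1=F_1$. By Lemma~\ref{Lgauge} there is $\xi$ such
that $K_1+\cG\xi\in\F^{m_j,b_j}$ is tangential. Take
$K=K_1+\cG\xi+\chi\phi L\otimes L$.
\end{proof}

\begin{proposition}\label{Piterate}
Let $H\in\X_0$ satisfy $E(H)\in\Y_j$ for some $j\ge1$. Then there is $K\in\X_j$
with $E(H+K)\in\F^\infty$.
\end{proposition}

\begin{proof}
The Christoffel symbols lie in $\F^{p,1+2\epsilon}$, and
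$E(H)\in\F^{m_{j-1}+1,b_j+2}$. By \eqref{bianchi} and \eqref{product},
\[
 \Div E(H)\in\F^{m_{j-1}+2,\,b_j+3+2\epsilon}
 \subset\F^{m_{j+1}+1,\,b_{j+1}+3}.
\]
Lemma~\ref{Lint} provides a symmetric $F\in\F^{m_{j+1}+1,b_{j+1}+2}$ with
$\Div F=\Div E(H)$. By Lemma~\ref{Llinear} there is $K_j\in\X_j$ with
$\cL K_j=F-E(H)$. Then, by Lemma~\ref{Lnonlinear},
\[
 E(H+K_j)=F+Q(H+K_j)-Q(H)\in\Y_{j+1}.
\]
Repeating this we obtain $K_i\in\X_i$ for all $i\ge j$, with
$E(H+K_j+\dots+K_l)\in\Y_{l+1}$.

Now $K_i\in t^{-(i-1)\epsilon}\F^{p,\delta}$, so that Borel's method applies. Let
$\kappa$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Choose
$T_i\to\infty$ so fast that the first $i$ seminorms of $\kappa(t/T_i)K_i$ in
$t^{-(i-2)\epsilon}\F^{p,\delta}$ are at most $2^{-i}$. The sum
$K=\sum\kappa(t/T_i)K_i$ is tangential, and $K-K_j-\dots-K_l\in\F^{m_l,b_l}$ for
all $l\ge j$. Hence $K\in\X_j$, and $E(H+K)\in\F^{m_l,b_l}$ for every $l$.
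\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Take $a=u_0/2$ and extend $C$ smoothly to $u\ge a$. We first construct a
linearized solution with radiation field $C$.

Let $K_0$ be the symmetric tensor which is tangent to the spheres of constant $t$
and $r$, and has components $(K_0)_{AB}=-\chi r^{2-p}C_{AB}$. By \eqref{data},
$K_0\in\F^{p,\delta}$. Since $K_0^{\mu\nu}L_\nu=0$, we have
$\Div K_0\in\F^{p+1,\delta+1}$. Since $(\partial_r+p/r)r^{-p}=0$, formula
\eqref{box} gives $\Box K_0\in\F^{p+2,\delta+2}$.

By Lemma~\ref{Lint} there is a symmetric $K_1\in\F^{p+1,\delta}$ with
$\Div(K_0+K_1)=0$, and $\Box K_1\in\F^{p+2,\delta+2}$ by \eqref{box}. By
Lemma~\ref{Lwave} there is a symmetric $K_2\in\F^{p+1,\delta}$ with
$\Box(K_0+K_1+K_2)=0$. The same lemma shows that $\Div K_2=0$. Applying
Lemma~\ref{Lgauge} to $K_0+K_1+K_2$ we obtain $H_0\in\X_0$ with
\[
 \cL H_0=0,\qquad \hat H_0+r^{-p}C\in\F^{p+1,\delta}\quad\text{for $r\ge t/2$.}
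\]

By Lemma~\ref{Lnonlinear}, $E(H_0)=Q(H_0)-Q(0)\in\Y_1$.
Proposition~\ref{Piterate} gives $K\in\X_1$ such that the metric of $H_0+K$ has
Ricci tensor in $\F^\infty$. Proposition~\ref{Pexact}, with $a'=u_0$, corrects it
to a vacuum metric $g$ with the stated global properties. Since
$\hat K\in\F^{p+\epsilon,\delta}$, \eqref{gAB} gives \eqref{expansion}. Finally,
for $\phi\in\F^{p+\epsilon,\delta}$ and fixed $u$ we have
$r^p\partial_u^j\phi=O(r^{p-\delta-j}+r^{-\epsilon})$, which gives \eqref{rad}.
\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{s4}

Take $a=u_0$. Modulo $\F^\infty$, the metrics $g$ and $g'$ are described by
tensors $H,H'\in\X_0$ with $E(H),E(H')\in\F^\infty$. Put $K=H'-H$. By
\eqref{gAB}, $r^p\partial_u^i\hat K\to0$ as $r\to\infty$ for all large $i$. We
shall improve the decay of $K$ by pulling $g'$ back with diffeomorphisms which
are the identity for $r\ge t/2$. These change neither $K$ in that region nor the
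limit defining $\mu$.

Suppose that $K\in\X_j$, as is the case for $j=0$. By Lemma~\ref{Lnonlinear} the
divergence-free tensor
\[
 \cL K=E(H')-E(H)-Q(H+K)+Q(H)
\]
lies in $\Y_{j+1}$. By Lemma~\ref{Llinear} it equals $\cL K_1$ for some
$K_1\in\X_{j+1}$. Lemma~\ref{Lrigid}, applied to $K-K_1\in\F^{p,b_j}$, gives
\[
 K=K_1+\cG(\chi\xi_f)+\cG\zeta .
\]
Here $\xi_f$ is the supertranslation \eqref{super}, with $f=0$ if $b_j>1$, and
$\zeta$ is a symbol of order $1-b_j$ vanishing for $r\ge t/2$. After cutting
$\zeta$ off for small $t$, the map $\mathrm{id}+\zeta$ is a diffeomorphism.
Pulling back by it changes $H'$ by $-\cG\zeta$, plus a symbol of order
$-b_j-\delta$ vanishing for $r\ge t/2$. So we can arrange that
\begin{equation}\label{step}
 K\in\cG(\chi\xi_f)+\X_{j+1}.
\end{equation}

The tensor $\cG(\chi\xi_f)$ is tangential, and lies in $\F^{m,1}$ for every $m$.
Hence $K\in\X_{j+1}$ if $b_{j+1}<1$, and also if $b_j>1$. The induction can
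therefore stop only when $\delta<1$, at the index $J$ for which $b_J<1<b_{J+1}$.
At that index \eqref{step} gives $K=O(t^{-1})$ on $\{r=t/2\}$. So
$r^{-2}(g'_{AB}-g_{AB})=-\hat K_{AB}+o(t^{-1})$ there. By \eqref{angular} and
\eqref{super}, $\mu$ exists and is the trace-free part of $2\D_A\D_Bf$. If
$\delta>1$, then $\mu=0$ directly from admissibility. This proves part~1.

Suppose that $\mu=0$. If $\delta<1$, the function $f$ found at the index $J$ is
then a combination of spherical harmonics of degree at most one, and $\xi_f$ is a
constant vector field. Thus $\cG(\chi\xi_f)=\cG((\chi-1)\xi_f)$, and this term
can be absorbed in $\zeta$. So the induction never stops. The successive
compositions $\Phi_j$ of our diffeomorphisms are the identity for $r\ge t/2$, and
$\Phi_{j+1}-\Phi_j$ is a symbol of order $1-b_j$. A Borel sum of these
differences gives a map $\Phi$, equal to the identity for $r\ge t/2$, such that
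each $\Phi-\Phi_j$ is a symbol of order $1-b_j$. It is a diffeomorphism for large
$t$, and $\Phi^*g'-g\in\F^\infty$. Part~2 now follows from
Proposition~\ref{Pexact}.

For part~3, note that $\cG(\chi\xi_f)\in\X_J$ is annihilated by $\cL$. By
Lemma~\ref{Lnonlinear}, $E(H+\cG(\chi\xi_f))\in\Y_{J+1}$.
Propositions~\ref{Piterate} and~\ref{Pexact} give a vacuum metric $g'$ described
by an element of $H+\cG(\chi\xi_f)+\X_{J+1}+\F^\infty$. By \eqref{gAB} it has the
same radiation field as $g$, and the computation above shows that it has the
required $\mu$. \qed

\section{Other forms of the data at $\scrim$}\label{s5}

For $n=3$ it is customary to prescribe the news $N=\partial_uC$. After slightly
decreasing $\delta$ if necessary, we can recover $C$ as $\int_{u_0}^uN$ for
$\delta<1$, and as $-\int_u^\infty N$ for $\delta>1$. Theorem~\ref{T1} then
gives:

\begin{corollary}
Let $N_{AB}$ be a smooth, symmetric, trace-free tensor on
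$[u_0,\infty)\times S^2$. Suppose that, for some $\delta>0$,
$|\partial_u^j\D^kN|\lesssim u^{-\delta-j}$ for all $j,k$. Then $N$ is the news
tensor on $\scrim$ of a past causally geodesically complete vacuum space-time, in
the sense that $r^{-1}\partial_ug_{AB}\to N_{AB}$ as $r\to\infty$.
\end{corollary}

One can equally prescribe the curvature. By \eqref{good} and \eqref{expansion},
$r^{-1}R_{uAuB}$ tends to $-\frac12\partial_uN_{AB}$, and $N$ is recovered by
integration from $u=\infty$. This limit is the free datum $\varsigma$
of~\cite{CP}, expressed in a Bondi frame: up to constants,
$\partial_uN=u^{-5}\varsigma$, with $1/u$ an affine parameter on the cone.
Cone-smooth data thus satisfy our hypothesis with $\delta=4$. For them \cite{CP}
provides a smooth conformal extension, which we do not recover. For general data
we only assert that $r^{-2}g$ extends continuously to $\scrim$, with limit
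$2\,du\,d(1/r)+s$; this is immediate from admissibility.

The decay of the metric in Theorem~\ref{T1} cannot be improved within the
admissible class. Indeed, by \eqref{defF2}, the radiation field of a
$\delta'$-admissible metric satisfies $\partial_u^jC=O(u^{p-\delta'-j})$ for
large $j$. Rescaling a vacuum metric replaces $C(u,\cdot)$ by
$\lambda^{-p}C(\lambda u,\cdot)$, and preserves the constants in \eqref{data}
exactly when $\delta=0$. Our iteration gains nothing in that borderline case,
which we leave open.

\appendix
\section{The flat wave equation}

In both appendices we work on $\cD_a$ and assume that $m\ge p$, $b>0$ and
$m-b\notin\Z$. Put
\[
 I\phi(t,\vec y)=\int_t^\infty\phi(t',\vec y)\,dt' .
\]
Then $\phi=-I\partial_t\phi$ for $\phi\in\F^{m,b}$.

\begin{lemma}\label{Lint}
The operator $I$ maps $\F^{m,b+1}$ to $\F^{m,b}$. Every vector field
$V\in\F^{m,b+1}$ is the divergence of a symmetric tensor in $\F^{m,b}$.
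\end{lemma}

\begin{proof}
The operator $I$ commutes with translations and rotations, and
$[y^\mu\partial_\mu,I]=I$. It therefore suffices to show that
$Iw_{m,c+1}\lesssim w_{m,c}$ for $c>0$, $c\ne m$. The term $t^{-c-1}$, and the
range $t'\ge2t$, where $u'\simeq t'$, contribute $O(t^{-c})$. The remaining
contribution is at most
\[
 t^{-m}\int_u^{2t}u'^{\,m-c-1}\,du'\lesssim t^{-c}+t^{-m}u^{m-c}.
\]
For the second claim take $F^{ij}=0$, $F^{0i}=-IV^i$ and
$F^{00}=-I(V^0+\partial_iIV^i)$.
\end{proof}

\begin{lemma}\label{Lwave}
\begin{enumerate}
\item If $m>p$ and $F\in\F^{m+1,b+2}$, there is $\phi\in\F^{m,b}$ with
 $\Box\phi=F$.
\item Let $\phi\in\F^{p,b}$ solve $\Box\phi=0$. Suppose that, for all large $j$,
 $r^p\partial_u^j\phi\to0$ as $r\to\infty$ at each fixed $(u,x^A)$. Then
 $\phi=0$. This applies in particular if $\phi\in\F^{m,b}$ with $m>p$.
\end{enumerate}
\end{lemma}

\begin{proof}
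Let $\|\cdot\|_{t,u}$ be the $L^2$ norm on the ball $\{r\le t-u\}$ at time $t$.
The energy inequality in a solid cone reads
\begin{equation}\label{energy}
 \|\partial\psi\|_{t,u}\le\|\partial\psi\|_{t_1,u}
 +\int_t^{t_1}\|\Box\psi\|_{t',u}\,dt',\qquad t_1\ge t\ge u\ge a .
\end{equation}

1. Choose $j$ so that $c:=b+j+1-m>1$. Let $\kappa$ be the cut-off from the proof
of Proposition~\ref{Piterate}, and put $F_T=(1-\kappa(t/T))\,\partial_t^jF$.
Uniformly in $T$,
\[
 |Z^k\partial^\alpha F_T|\lesssim t^{-m-1}u^{-c-|\alpha|},\qquad
 \|Z^k\partial^\alpha F_T\|_{t,u}\lesssim t^{p-m-1}u^{1/2-c-|\alpha|}.
\]
Let $\psi_T$ solve $\Box\psi_T=F_T$ and vanish for $t\ge2T$. The commutator of
each $Z$ with $\Box$ is a constant multiple of $\Box$. Since $m>p$,
\eqref{energy} gives
\[
 \|Z^k\partial^\alpha\partial\psi_T\|_{t,u}\lesssim t^{p-m}u^{1/2-c-|\alpha|}.
\]
We pass to pointwise bounds as in~\cite{Klainerman}; the compact set
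$\{t\le4a\}$ may be ignored. At a point with $r\ge t/2$, the Sobolev inequality
on the shell $\{u\le u'\le3u/2\}$ gives
\[
 |\phi|\lesssim t^{-p}\sum_{k\le n}
 \big(u^{-1/2}\|Z^k\phi\|_{t,u}+u^{1/2}\|\partial Z^k\phi\|_{t,u}\big).
\]
At a point with $r\le t/2$ we use the rescaled Sobolev inequality on the ball of
radius $3t/4$, where $u\simeq t$. In both cases
$|Z^k\partial^\alpha\partial\psi_T|\lesssim t^{-m}u^{-c-|\alpha|}$. So a
subsequence of $\partial_t\psi_T$ converges to some $\psi\in\F^{m,b+j+1}$ with
$\Box\psi=\partial_t^{j+1}F$. By Lemma~\ref{Lint}, $\phi=(-I)^{j+1}\psi$ has the
required properties.

2. Let $\psi=\partial_t^j\phi$ with $j$ large. Then
$r^p|\partial\psi|\lesssim u^{p-b-j-1}$, which is square integrable in $u$. By
the hypothesis and \eqref{good}, $r^p|\partial\psi|\to0$ as $t\to\infty$ at fixed
$(u,x^A)$. Dominated convergence gives $\|\partial\psi\|_{t_1,a}\to0$ as
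$t_1\to\infty$. Hence $\partial\psi=0$ by \eqref{energy}, and
$\phi=(-I)^{j+1}\partial_t\psi=0$.
\end{proof}

\section{The Bondi gauge}

Here we also assume $b\ne1$. For a vector field
$\xi=\xi^u\partial_u+\xi^r\partial_r+\xi^A\partial_A$ one computes
\begin{equation}\label{gauge}
\begin{gathered}
 (\cG\xi)_{rr}=-2\partial_r\xi^u,\qquad
 (\cG\xi)_{rA}=r^2s_{AB}\partial_r\xi^B-\D_A\xi^u,\\
 (\cG\xi)_{ru}=\frac{2p}r\xi^r-\partial_r\xi^u+\D_A\xi^A ,
\end{gathered}
\end{equation}
and
\begin{equation}\label{angular}
 (\widehat{\cG\xi})_{AB}=\text{trace-free part of }\ 2s_{C(A}\D_{B)}\xi^C .
\end{equation}
For $f\in C^\infty(S^{n-1})$ the three expressions \eqref{gauge} vanish on the
supertranslation
\begin{equation}\label{super}
 \xi_f=f\,\partial_u+\frac1{2p}(\D^A\D_Af)\,\partial_r
 -\frac1r(\D^Af)\,\partial_A ,
\end{equation}
whose Cartesian components depend only on the angles.

\begin{lemma}\label{Lgauge}
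Let $K\in\F^{m,b}$ be symmetric, with $\Div K=0$. There is $\xi\in\F^{m,b-1}$
such that $K+\cG\xi$ is tangential, and $\widehat{\cG\xi}\in\F^{m+1,b}$ for
$r\ge t/2$.
\end{lemma}

\begin{proof}
Put $q^\mu=\chi K^{\mu\nu}L_\nu$. The divergence condition reads
$L_\nu\partial_tK^{\mu\nu}=\bar\partial_\nu K^{\mu\nu}$. Hence
$\partial_tq\in\F^{m+1,b+1}$, and $q\in\F^{m+1,b}$ by Lemma~\ref{Lint}. We solve
$(\cG\xi)_{r\mu}=-q_\mu$ on $\{r\ge t/4\}$, and then multiply $\xi$ by $\chi$. By
\eqref{gauge} the equations are
\[
 2\partial_r\xi^u=q_r,\qquad r^2s_{AB}\partial_r\xi^B=\D_A\xi^u-q_A,\qquad
 2p\,\xi^r=r(\partial_r\xi^u-\D_A\xi^A-q_u),
\]
where $q_r$, $q_u$ and $r^{-1}q_A$ lie in $\F^{m+1,b}$.

By \eqref{defF2}, integration in $r$ from infinity maps $\F^{m'+1,b'+1}$ to
$\F^{m',b'}$ when $m',b'>0$. If $b>1$ this gives $\xi^u\in\F^{m,b-1}$. If $b<1$
we set instead, omitting the angles,
\[
 2\xi^u(u,r)=\int_{a/3}^rq_r(a,r')\,dr'
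 -\int_r^\infty\big(q_r(u,r')-q_r(a,r')\big)\,dr' .
\]
As $m>b$, the two integrands are $O(r'^{-b})$ and $O(u\,r'^{-b-1})$. So $\xi^u$
and its angular derivatives are $O(r^{1-b})$. The derivatives
$2\partial_u\xi^u=-\int_r^\infty\partial_uq_r$ and $2r\partial_r\xi^u=rq_r$ lie
in $\F^{m,b}$ and $\F^{m,b-1}$. Thus $\xi^u\in\F^{m,b-1}$ in this case too.

The second equation now prescribes $\partial_r\xi^A\in\F^{m+2,b+1}$, and
integration from infinity gives $\xi^A\in\F^{m+1,b}$. The third gives
$\xi^r\in\F^{m,b-1}$. So the Cartesian components of $\xi$ lie in $\F^{m,b-1}$,
and the last claim follows from \eqref{angular}.
\end{proof}

\begin{lemma}\label{Lrigid}
Let $p-b\notin\Z$, and let $K\in\F^{p,b}$ be tangential, with $\cL K=0$. Suppose
that, for all large $j$, $r^p\partial_u^j\hat K\to0$ as $r\to\infty$ at each
fixed $(u,x^A)$. Then $K=\cG(\chi\xi_f+\zeta)$, where $f\in C^\infty(S^{n-1})$
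and $\zeta$ is a symbol of order $1-b$ vanishing for $r\ge t/2$. If $b>1$ then
$f=0$.
\end{lemma}

\begin{proof}
Let $\dot g=-K+(n-1)^{-1}(\tr_\eta K)\,\eta$ be the corresponding linearized
metric, and $\dot R\in\F^{p,b+2}$ its linearized Riemann tensor. The linearized
Ricci tensor vanishes, so $\Box\dot R=0$ by the Bianchi identities. For
$r\ge t/2$ we have $\dot g_{rr}=\dot g_{rA}=0$ and
$\dot g_{AB}=-r^2\hat K_{AB}$. By \eqref{good}, modulo $\F^{p+1,b+2}$ the tensor
$\dot R$ is a constant multiple of the Kulkarni--Nomizu product of
$du\otimes du$ with $\partial_t^2\dot g$. Terms of $\dot g$ containing $du$ do
not contribute to this product, which therefore involves only
$\partial_t^2\hat K$. Part~2 of Lemma~\ref{Lwave} gives $\dot R=0$.

Since $\cD_a$ is convex, it follows that
$\dot g_{\mu\nu}=-2\partial_{(\mu}\xi_{\nu)}$ for some $\xi$, that is,
$K=\cG\xi$. The second derivatives of $\xi$ are combinations of first derivatives
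of $\dot g$, and so lie in $\F^{p,b+1}$. Hence
$\partial\xi+I\partial_t\partial\xi$ is a constant matrix, which is antisymmetric
because $\dot g$ decays. Subtracting a Killing field we obtain
$\partial\xi\in\F^{p,b}$. If $b>1$, the same argument removes a translation and
gives $\xi\in\F^{p,b-1}$. If $b<1$, integration from the vertex of $\cD_a$ gives
$\xi=O(t^{1-b})$.

For $r\ge t/2$ the expressions \eqref{gauge} vanish. Thus $\xi^u=f(u,x^A)$, and
$f$ does not depend on $u$ because $\partial_t\xi\to0$ as $r\to\infty$. Next,
$\xi^A+r^{-1}\D^Af$ does not depend on $r$, and so vanishes because $\xi=o(r)$.
The last equation of \eqref{gauge} then gives $\xi=\xi_f$ in this region. If
$b>1$, then $\xi\to0$ and $f=0$. Take $\zeta=\xi-\chi\xi_f$.
\end{proof}

\end{document}
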